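\documentclass[12pt,a4paper]{scrartcl}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\GI}{\mathsf{GI}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\code}{\operatorname{code}}
\newcommand{\solve}{\operatorname{solve}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cG}{\mathcal{G}}

\title{Graph Isomorphism on Graphs of\\ Twin-Width Two and Three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
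Twin-width measures how well a graph can be contracted to a point by merging
sets of vertices with nearly the same neighbours. Graph isomorphism is known
to be decidable in polynomial time on graphs of twin-width one, and to be as
hard on graphs of twin-width four as it is in general. We settle the two
remaining cases. The problem is in polynomial time on graphs of twin-width at
most two, even if no contraction sequence is given, and it is $\GI$-complete
on graphs of twin-width at most three. The algorithm resembles in outline the method of
Bulian and Dawar~\cite{BD}, which separates a graph canonically into a part
accessible to Luks's techniques and a part that can be eliminated component by
component.
\end{abstract}

\section{Introduction}

Two graphs are isomorphic if they differ only in the names of their vertices.
Deciding this is the \emph{graph isomorphism problem} ($\GI$). It can be
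solved in quasipolynomial time~\cite{Babai}, and polynomial-time algorithms
exist for many restricted classes, such as graphs of bounded
degree~\cite{Luks}, graphs excluding a topological minor~\cite{GM} and graphs
of bounded rank-width~\cite{GS}. On other classes the problem is
\emph{$\GI$-complete}, that is, polynomial-time equivalent to the general
case. The parameter \emph{twin-width} of Bonnet et al.~\cite{TW1} gives rise
to classes of both kinds. Berg\'e et al.~\cite{BBD} showed that subdividing
every edge of a graph logarithmically often reduces its twin-width to at most
four, so the problem is $\GI$-complete from twin-width four onwards. At the
other end, Heinrich et al.~\cite{HLPR} recently proved that the
Weisfeiler--Leman algorithm decides isomorphism of graphs of twin-width one.
For twin-width two there are partial results. Such graphs have bounded
tree-width if they exclude a fixed complete bipartite subgraph~\cite{BGGHPS},
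and bounded rank-width if they are stable~\cite{HLPR}. This does not cover the
whole class, which contains all unit interval graphs~\cite{TW3} and therefore
has unbounded rank-width~\cite{GR}. For twin-width three, hardness cannot be
obtained by subdivision alone, since the graphs whose long subdivisions have
twin-width at most three exclude a fixed minor~\cite{ACHO}.

We determine the complexity of the problem for both of the missing values.
Isomorphism of graphs of twin-width at most two is decidable in polynomial
time, and isomorphism of graphs of twin-width at most three is
$\GI$-complete. The algorithm receives only the two graphs and never
constructs a contraction sequence.

Our algorithm resembles in outline the treatment by Bulian and Dawar~\cite{BD} of graphs of
small elimination distance to bounded degree. Such a graph is defined by an
elimination order which isomorphisms need not respect. They use this order
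only in the analysis. The algorithm applies an invariant threshold, on the
degree of a vertex, to separate the graph into two parts. One is handled by
Luks's methods. The other has a tree-like decomposition, which is labelled
with the isomorphism types of the components that remain. A contraction
sequence is a witness of the same non-canonical kind, and we too combine
Luks's methods with a recursion on components. Our graphs may be dense, and
both the threshold and the means of elimination differ. Our threshold is placed on the dimension of an
eigenspace. A colour class with an invariant space of small dimension can be
split, and the symmetries of the pieces form a group to which Luks's methods
apply. When no class can be split, we eliminate by complementing the edges
between those pairs of classes that are mostly adjacent. The main structural
result is that, for twin-width two, this always disconnects the graph.

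Several other ingredients have precedents. Small eigenspaces are used for
isomorphism testing in~\cite{BGM,EP}, and spectral arguments also appear in
Neuen's recent algorithm for tournaments~\cite{NeuenT}. That their absence
forces quasirandomness is the principle behind Gowers's quasirandom
groups~\cite{Gowers}. Complementation followed by a split into components is
used by Grohe and Neuen~\cite{GN} for rank-width. The argument by which we
exclude certain red paths is adapted from Bergougnoux et al.~\cite{BGGHPS}.
The hardness proof merges long paths vertex by vertex, as in~\cite{BBD}. Its
new element is a dense gadget at which one path can change its place among the
others without raising the red degree to four.

Section~\ref{S:prelim} fixes notation and Section~\ref{S:groups} provides the
group-theoretic tools. Section~\ref{S:three} contains the hardness result.
In Section~\ref{S:reducible} we introduce the threshold, and in
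Section~\ref{S:elimination} we prove the structural result for twin-width two.
The algorithm is given in Section~\ref{S:algorithm}.

\section{Preliminaries}\label{S:prelim}

Graphs are finite, simple and undirected, and $G[C]$ is the subgraph of $G$
induced by $C$. Isomorphisms of coloured graphs preserve each colour. The
\emph{density} of a relation $R\subseteq X\times Y$ is $|R|/(|X||Y|)$.

Two distinct parts of a partition of $V(G)$ are \emph{red-adjacent} if there
is both an edge and a non-edge between them. Otherwise they are
\emph{complete} or \emph{anticomplete} to each other. The \emph{red degree} of
a part is the number of parts red-adjacent to it.

\begin{definition}
A \emph{$k$-sequence} for $G$ is a sequence $\cP_0,\cP_1,\dots$ of partitions
of $V(G)$ that starts with the partition into singletons and ends with a
single part, such that each partition arises from the previous one by merging
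two parts, and every part of every partition has red degree at most $k$. The
\emph{twin-width} of $G$ is the least $k$ for which $G$ has a $k$-sequence.
\end{definition}

Twin-width does not increase on passing to an induced subgraph.

A \emph{coherent configuration} on a set $V$ is a partition of $V\times V$
into \emph{basis relations} with three properties. The diagonal is a union of
basis relations, the transpose of a basis relation is a basis relation, and
the complex span $\cA$ of their adjacency matrices is closed under
multiplication. The basis relations on the diagonal partition $V$ into
\emph{fibres}. Each basis relation is contained in $X\times Y$ for some fibres
$X,Y$, and is \emph{biregular}: its row sums over $X$ are all equal, and so
are its column sums over $Y$. We write $\cA_X$ for the algebra of matrices in
$\cA$ supported on $X\times X$, viewed as acting on $\mathbb{C}^X$. It is
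closed under conjugate transposition, and hence semisimple. If $J$ is the
all-ones matrix, then $J/|X|$ is one of its central primitive idempotents.
For these facts see~\cite{CP}.

Let $G$ be a graph with $n$ vertices and a vertex colouring $\chi$. The
\emph{Weisfeiler--Leman algorithm} starts with
$\psi_0(u,v)=(\chi(u),\chi(v),a)$, where $a\in\{0,1,2\}$ records whether $u$
and $v$ are equal, adjacent or neither. It then computes
\[
\psi_{j+1}(u,v)=\bigl(\psi_j(u,v),\
\{\!\{(\psi_j(u,w),\psi_j(w,v))\mid w\in V(G)\}\!\}\bigr),
\]
where double braces denote a multiset. The colour classes of
$\psi:=\psi_{n^2}$ form a coherent configuration in which $E(G)$ is a union of
basis relations.

Groups act on the right. Permutation groups are given by generators, and a
coset $\Delta\lambda$ by generators of $\Delta$ together with $\lambda$. If
$\Gamma$ acts on a set containing $s$ and $t$, the \emph{transporter}
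$\Tr(s,t):=\{\gamma\in\Gamma\mid s^\gamma=t\}$ is empty or a coset. We freely
use the standard polynomial-time algorithms for membership, orbits, pointwise
stabilisers, block systems and kernels.

\section{Isomorphism under groups with small composition factors}
\label{S:groups}

Let $\cG_d$ be the class of finite groups whose non-abelian composition
factors have order at most $d$. It is closed under subgroups, quotients and
extensions. We need the following form of the results behind the isomorphism
test for bounded degree.

\begin{theorem}[\cite{Luks,BCP,BL}]\label{T:luks}
For every $d$ there is an $\omega\ge1$ such that each primitive permutation
group of degree $q$ in $\cG_d$ has order at most $q^\omega$. Moreover, for
fixed $d$ and a given group $\Gamma\le\Sym(I)$ in $\cG_d$, one can compute in
polynomial time the elements of a coset in $\Gamma$ that carry one colouring
of $I$ to another, and the intersection of two cosets in $\Gamma$.
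\end{theorem}

We have to compare multisets of objects about which we know only the
transporters. Miller~\cite{Miller} solved this problem for subsets of $I$, and
Schweitzer and Wiebking~\cite{SW} treat sets of cosets. The proof below uses
their method of grouping objects by their restrictions. We include it because
we need polynomial time for all groups in $\cG_d$.

\begin{lemma}\label{L:multisets}
Fix $d$. Let $\Gamma\le\Sym(I)$ be in $\cG_d$, with $I\ne\emptyset$, and let
$S,S'$ be finite multisets of points of a set on which $\Gamma$ acts. Given
$\Tr(s,s')$ for all $s\in S$ and $s'\in S'$, we can compute $\Tr(S,S')$ in
time polynomial in $|I|+|S|+|S'|$.
\end{lemma}
\begin{proof}
We may assume that $S$ and $S'$ meet the same orbits of $\Gamma$, as otherwise
the answer is empty. By composing the given transporters we then obtain
$\Tr(s,t)$ for any $s,t$ that are given as images of members of $S$ or $S'$.

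For $C\subseteq I$, let $\Gamma_{(C)}$ be the pointwise stabiliser of $C$. The
\emph{$C$-trace} $s|C$ is the orbit of $s$ under $\Gamma_{(C)}$. An element
$\gamma$ maps $s|C$ to $s^\gamma|C^\gamma$. The elements that map $C$ to $C'$
and $s|C$ to $t|C'$ form the set
$\Gamma_{(C)}\{\gamma\in\Tr(s,t)\mid C^\gamma=C'\}$, which we can compute by
Theorem~\ref{T:luks}. So we can compare traces and compute the action on them.

We define a procedure $\solve(\Lambda,C,U,A,A')$. Here
$\Lambda=\Delta\lambda$ is a coset in $\Gamma$, the sets $C$ and
$U\neq\emptyset$ are disjoint and $\Delta$-invariant, and $A,A'$ are non-empty
submultisets of $S,S'$. All members of $A$ have the same $C$-trace, all
members of $A'$ have the same $C^\lambda$-trace, and every element of
$\Lambda$ maps the first of these traces to the second. The procedure returns
the elements of $\Lambda$ that map the multiset of $(C\cup U)$-traces of $A$
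to the multiset of $(C\cup U)^\lambda$-traces of $A'$. To prove the lemma it
suffices to call $\solve(\Gamma,\emptyset,I,A,A')$ for the members $A,A'$ of
$S,S'$ in each orbit, and to intersect the results.

Suppose $|U|=1$. The common $C$-trace splits into at most $|I|$ traces on
$C\cup U$, which are permuted by $\Delta$. We colour each by its multiplicity
in $A$, do the same for $A'$, and apply Theorem~\ref{T:luks}.

Suppose $\Delta$ is transitive on $U$ and $|U|>1$. Choose a system of $q\ge2$
blocks on which $\Delta$ acts primitively. The kernel of this action has index
at most $q^\omega$. We call the procedure on each of its cosets in $\Lambda$
and return the union of the results.

Suppose finally that $U$ is the disjoint union of non-empty invariant sets
$U_1,U_2$. Compute $\Lambda_1=\solve(\Lambda,C,U_1,A,A')$ and stop if it is
empty. Let $B$ be the set of $(C\cup U_1)$-traces of members of $A$, and let
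$A_b$ consist of the members with trace $b$. Define $B'$ and $A'_{b'}$
likewise. For all $b\in B$ and $b'\in B'$, compute
\[
\Lambda_{b,b'}=\solve\bigl(\{\gamma\in\Lambda_1\mid b^\gamma=b'\},\
C\cup U_1,\ U_2,\ A_b,\ A'_{b'}\bigr),
\]
which is empty if the first argument is. We must return those
$\gamma\in\Lambda_1$ with $\gamma\in\Lambda_{b,b^\gamma}$ for all $b\in B$.
Consider a coset $\Delta'\lambda'\subseteq\Lambda_1$ and a $\Delta'$-invariant
set $B_0\subseteq B$. The elements of this coset that satisfy the condition
for all $b\in B_0$ are those that carry one fixed multiset of traces to
another, so they form a coset or the empty set. If $|B_0|=1$, they are found
by one coset intersection. Luks's recursion on $B$ therefore applies: it
treats orbits one after another, and splits a transitive action along a
primitive block system as above. It takes polynomial time.

Let $m$ be the length of the longest orbit of $\Delta$ on $U$. By induction,
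the number of calls to $\solve$ is at most $|A||A'|(2|U|m^{\omega+1}-1)$. In
the transitive case this holds because the kernel has orbits of length at most
$m/q$. In the intransitive case it holds because
$\sum_{b,b'}|A_b||A'_{b'}|=|A||A'|$.
\end{proof}

A \emph{term over $I$} is built from elements of $I$ and natural numbers by
forming tuples and finite multisets. Permutations of $I$ act on terms, fixing
the numbers. We store each distinct subterm only once.

\begin{corollary}\label{C:terms}
For fixed $d$ and a given group $\Gamma\le\Sym(I)$ in $\cG_d$, the transporter
between two terms over $I$ can be computed in polynomial time.
\end{corollary}
\begin{proof}
Compute the transporters between all pairs of subterms, from the bottom up.
Use coset intersection for tuples and Lemma~\ref{L:multisets} for multisets.
\end{proof}

\section{Graphs of twin-width three}\label{S:three}

We begin with the hardness result, which does not depend on the other
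sections. The reduction replaces the edges of a bipartite graph by long paths.
At one end, the paths have to be merged in an order that suits one side of the
bipartition, and at the other end in an order that suits the other side. In
between we insert gadgets that allow the order to be changed. They treat all
paths alike, and so reveal nothing about either order.

\begin{definition}
Let $B$ be a connected bipartite graph with sides $V_1,V_2$ and $N\ge3$ edges.
Put $g=N+6$, $k=N^2+N$ and $L=(k+1)g+2k$. Replace each edge by a path with $L$
inner vertices. These vertices form a \emph{strand} and occupy the
\emph{levels} $1,\dots,L$, counted from $V_1$. Divide the levels into
\emph{gaps} $0,\dots,k$ of $g$ successive levels each, with two levels between
one gap and the next. The $2N$ vertices on two such levels form a \emph{lock}.
The graph $G_B$ is obtained by complementing the subgraph induced by each
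lock.
\end{definition}

Thus a lock induces a complete graph minus a perfect matching.

\begin{lemma}\label{L:reduction}
Let $B,B'$ be connected bipartite graphs with $N\ge3$ edges each, neither of
which is a cycle. Then $B\cong B'$ if, and only if, $G_B\cong G_{B'}$.
\end{lemma}
\begin{proof}
An isomorphism from $B$ to $B'$ preserves or exchanges the sides. Since the
pattern of gaps and locks is symmetric, it extends in either case.

Conversely, the vertices in locks have degree $2N-1$ and all others have
degree at most $N$. The locks are therefore the components of the subgraph
induced by the vertices of degree $2N-1$. Complementing them recovers the
subdivision of $B$. This has a vertex of degree other than two, and the
vertices of $B$ are those whose distance from it is a multiple of $L+1$.
\end{proof}

To bound the twin-width, we add three \emph{spare} strands, which are not
attached to $B$ but take part in the locks like the \emph{ordinary} ones. It
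suffices to find a $3$-sequence for this larger graph. Call two vertices
\emph{consecutive} if they were adjacent before the complementation. Directly
from the construction we have:
\begin{itemize}
\item[$(\ast)$] If two parts are red-adjacent, then either they contain
consecutive vertices, or they both meet some lock and at least one of them is
not contained in that lock.
\end{itemize}
In the rest of this section, a list of the \emph{neighbours} of a part is a
list that includes every part red-adjacent to it. Unless stated otherwise,
such lists follow from $(\ast)$.

An \emph{arrangement} distributes the strands among three stacks, each with a
spare strand at the bottom. A \emph{move} takes the top strand of one stack,
which must be ordinary, and puts it on top of another.

\begin{definition}
A partition \emph{displays} an arrangement \emph{in gap $j$} if the following
hold.
\begin{enumerate}
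\item One part $P$ consists of $V_1$ and all levels up to and including the
second level of gap $j$.
\item Each ordinary strand $s$ has a \emph{frontier} $f(s)$, which is a level
of gap $j$ other than the first two and the last. In each stack the frontiers
decrease strictly from bottom to top.
\item For each stack and each level $\ell$ beyond $P$, the vertices on level
$\ell$ of the spare strand and of the strands $s$ in the stack with
$f(s)\ge\ell$ form a part. These parts form the \emph{spine} of the stack.
\item All other parts are singletons.
\end{enumerate}
\end{definition}

Here $P$ has three neighbours, one on each spine. A spine part has at most two
neighbours among $P$ and its own spine. If it lies on level $f(s)$, it has the
next vertex of $s$ as a third. A singleton outside the spines has red degree
at most one. All this remains true if the frontiers lie beyond gap $j$,
provided that they are strictly decreasing and smaller than $L$. Raising a
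frontier by one is a single merge. So we may advance the frontiers to any
later strictly decreasing positions below $L$, by treating each stack from the
bottom up.

The next lemma shows that one move can be made at each lock.

\begin{lemma}\label{L:move}
Suppose a partition displays an arrangement in gap $j<k$. By merges that keep
the red degree at most three, we can reach a partition that displays, in gap
$j+1$, either the same arrangement or the result of any chosen move.
\end{lemma}
\begin{proof}
Suppose the strand $s$ is to move from stack $1$ to stack $2$. Let $v$ and $u$
be its first and second vertex in the next lock, and let $z$ be the first
level after this lock. Advance all frontiers except $f(s)$ into gap $j+1$, to
levels that are at least $z+5$ and precede the last level of that gap. There
is room for this since $g=N+6$. Let $Z_i$ be the spine part of stack $i$ on
level $z$. Now proceed as follows.
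\begin{enumerate}
\item For $i=2,3$, merge the spine parts of stack $i$ before the lock into
$P$, in order of level. Then merge its two spine parts in the lock into a part
$K_i$, with neighbours $P$ and $Z_i$.
\item Merge $K_2$ and $K_3$ into $K_{23}$, with neighbours $P,Z_2,Z_3$. Now
$P$ has only two neighbours.
\item Merge the spine parts of stack $1$ before the lock into $P$, in order of
level. From level $f(s)$ on, $P$ has the next vertex of $s$ as a third
neighbour. Merge the two spine parts of stack $1$ in the lock into $K_1$, with
neighbours $P$ and $Z_1$.
\item Merge the remaining vertices of $s$ up to and including $v$ into $P$, in
order of level. The only vertex of the lock in $P$ is $v$, which is not
adjacent to $u$. Hence $u$ is anticomplete to $P$. It is complete to $K_1$ and
$K_{23}$. So the only neighbours of $P$ are $K_1$ and $K_{23}$.
\item Merge $Z_1$ into $P$. Then $u$ is still anticomplete to $P$, and the
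neighbours of $P$ are $K_1$, $K_{23}$ and the spine part of stack $1$ on level
$z+1$.
\item Merge $K_1$ and $K_{23}$ into $K$. As $Z_1\subseteq P$, the neighbours
of $K$ are $P,Z_2,Z_3$.
\item Merge $u$ into $Z_2$. Both $u$ and $Z_2$ are anticomplete to $P$. So the
new part has as neighbours only $K$, the next spine part of stack $2$, and the
vertex of $s$ on level $z$.
\item Merge $K$ into $P$, which again has one neighbour on each spine.
\item Merge the vertices of $s$ on levels $z,\dots,z+3$, in this order, into
the corresponding spine parts of stack $2$. Then merge the remaining spine
parts on levels $z$ and $z+1$ into $P$, in order of level.
\end{enumerate}
The result displays the new arrangement, with $f(s)=z+3$. Parts not mentioned
in a step have at most three neighbours by $(\ast)$ and the description
preceding the lemma. To keep the arrangement unchanged, advance all frontiers
at the start and omit everything that concerns $s$.
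\end{proof}

It remains to deal with the two ends of the strands.

\begin{lemma}\label{L:three}
The graph $G_B$ has twin-width at most three.
\end{lemma}
\begin{proof}
List the ordinary strands as $s_1,\dots,s_N$, so that those with a common end
in $V_1$ are listed together. Let $P$ consist of the first vertex of the spare
strand of stack $1$. For $i=1,\dots,N$, merge the first vertex of $s_i$ into
$P$, and then merge its vertices on levels $2,\dots,g-i$ into the spine, in
order of level. If $s_i$ is the last strand at its end $a\in V_1$, also merge
$a$ into $P$. Throughout, the neighbours of $P$ are the spine part on level
$2$, the current vertex $a$ and, for one step, the second vertex of $s_i$. The
vertex $a$ is red-adjacent at most to $P$. Each spine part has at most three
neighbours, because $s_i$ stops before the frontiers of the earlier strands.
Now merge the spine part on level $2$, and the first two vertices of the other
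spare strands, into $P$ in order of level. The partition displays in gap $0$
an arrangement with all ordinary strands in stack $1$.

At most $N+N^2=k$ moves suffice to put stack $1$ into any other order. First
move all ordinary strands to stack $2$. Then fetch them back in the desired
order, using stacks $2$ and $3$ to uncover each in turn. By
Lemma~\ref{L:move}, we can therefore display in gap $k$ an arrangement in
which all ordinary strands are in stack $1$, and those with a common end in
$V_2$ are together.

Merge the two other spare strands into $P$, vertex by vertex. Next, working up
from the bottom of stack $1$, merge each strand into the spine as far as level
$L$. After the last strand with end $b\in V_2$, merge $b$ into the last spine
part. The neighbours of that part are only the preceding spine part and the
current vertex $b$. In the end the parts form a path, which we contract from
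one end.
\end{proof}

\begin{theorem}\label{T:three}
Isomorphism of graphs of twin-width at most three is $\GI$-complete.
\end{theorem}
\begin{proof}
Given a graph with at least three vertices, add a vertex adjacent to all
others and subdivide every edge once. The result $B$ is connected and
bipartite, it is not a cycle, and it determines the original graph up to
isomorphism. Two such graphs with different numbers of edges are not
isomorphic. Otherwise we apply Lemmas~\ref{L:reduction} and~\ref{L:three},
noting that $G_B$ has $O(N^4)$ vertices and is computable in polynomial time.
\end{proof}

\section{Reducible fibres}\label{S:reducible}

We now turn to the algorithm. This section defines the threshold, loosely
analogous to the degree bound in~\cite{BD}, and describes what happens on
either side of it. It applies to any coherent configuration. Fix the constants
\[
c=10^{20},\qquad \varepsilon=c^{-1/2}=10^{-10},\qquad \delta=10^{-8}.
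\]

\begin{definition}
A central primitive idempotent $e$ of $\cA_X$ is \emph{small} if $e\ne J/|X|$
and $\rank e\le c^2$. The fibre $X$ is \emph{reducible} if $\cA_X$ has a small
idempotent, and \emph{irreducible} otherwise.
\end{definition}

Relations on an irreducible fibre are evenly distributed, in the following
sense.

\begin{proposition}\label{P:mixing}
Let $X$ be an irreducible fibre. Then $|X|=1$ or $|X|>c$. Moreover, if $Y$ is
a fibre and $R\subseteq X\times Y$ is a union of basis relations of density
$\sigma$, then for all $S\subseteq X$ and $T\subseteq Y$,
\[
\bigl|\,|R\cap(S\times T)|-\sigma|S||T|\,\bigr|\le\varepsilon|X||Y|.
\]
\end{proposition}
\begin{proof}
We first show that any non-zero $M\in\cA_X$ with zero row sums has rank
greater than $c$. Choose a central primitive idempotent $e$ with $Me\ne0$.
Since $MJ=0$, we have $e\ne J/|X|$, and so $\rank e>c^2$. The algebra $\cA_Xe$
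is a full matrix algebra, say of dimension $h^2$, and the image of $e$ is a
sum of $m$ copies of its simple module. Hence $\rank e=hm$ and
$\rank M\ge\rank Me\ge m$. A matrix in $\cA_X$ is determined by any one of its
columns, since each basis relation on $X$ meets each column. So $\cA_Xe$
embeds linearly into the image of $e$, and $h\le m$. It follows that
$m^2\ge hm>c^2$, as required.

Applying this to the identity matrix minus $J/|X|$ gives the first assertion.
For the second, let $D$ be the $X\times Y$ adjacency matrix of $R$ with
$\sigma$ subtracted from every entry. We may assume that $D\neq0$. By
biregularity, $DD^{\mathsf T}\in\cA_X$ has zero row sums. Let $\theta^2$ be
its largest eigenvalue. The projection onto the corresponding eigenspace is a
polynomial in $DD^{\mathsf T}$ without constant term, and so has rank greater
than $c$. Thus $c\theta^2\le\operatorname{tr}DD^{\mathsf T}\le|X||Y|$. The
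quantity to be bounded is $|1_S^{\mathsf T}D1_T|\le\theta\sqrt{|S||T|}$, which
is at most $\varepsilon|X||Y|$.
\end{proof}

A reducible fibre, on the other hand, can be split. Suppose the basis
relations are the colour classes of a colouring $\psi$. For a small idempotent
$e$ of $\cA_X$, let $E_e$ be the equivalence relation on $X$ that relates $x$
and $x'$ if their columns in $e$ are equal. The \emph{quotient} $Q_E$ by such
a relation $E$ has the classes of $E$ as its points. Each ordered pair $(B,B')$
of classes, equal or not, is coloured by the set
$\{\psi(x,x')\mid x\in B,\ x'\in B'\}$. A \emph{base} of $Q_E$ is a tuple
$(B_1,\dots,B_r)$ of classes, with $r\le c^2$, such that each class $B$ is
determined by the colours of $(B,B_1),\dots,(B,B_r)$.

\begin{proposition}\label{P:quotient}
There is an absolute constant $d$ such that, for every small idempotent $e$,
the relation $E=E_e$ is a union of basis relations and has at least two
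classes, $Q_E$ has a base, and $\Aut(Q_E)\in\cG_d$. The set of all such
relations can be computed in polynomial time.
\end{proposition}
\begin{proof}
The matrix $e$ is an orthogonal projection, so its entries are the inner
products of its columns. The inner product of the columns of $x$ and $x'$
therefore depends only on $\psi(x,x')$, and all columns have the same norm.
Hence $E$ is a union of basis relations. As $e$ is non-zero and has zero row
sums, its columns are not all equal.

Identify the classes with the distinct columns. They span a space of dimension
$r\le c^2$, and the colour of a pair determines its inner product. Thus any
$r$ linearly independent columns form a base. Also, each automorphism of $Q_E$
extends uniquely to a unitary map of this space. By Jordan's
theorem~\cite[Theorem~14.12]{Isaacs}, a finite subgroup of
$\mathrm{GL}_r(\mathbb{C})$ has an abelian normal subgroup whose index is
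bounded in terms of $r$. We let $d$ be such a bound for all $r\le c^2$.

For the computation, consider the rational span of the basis matrices on $X$.
The central primitive idempotents of a semisimple algebra over $\mathbb{Q}$
can be found in polynomial time~\cite{FR}. Each of them, say $\bar e$, is the
sum of the Galois conjugates of a central primitive idempotent $e$ of $\cA_X$.
The number of conjugates is the dimension over $\mathbb{Q}$ of the centre of
the component given by $\bar e$. They all have the same rank, so we can
compute $\rank e$. Finally, a rational vector is annihilated by $e$ exactly
when it is annihilated by $\bar e$. So $e$ and $\bar e$ have the same pairs of
equal columns.
\end{proof}

\section{Canonical elimination for twin-width two}\label{S:elimination}

In this section we show that a graph of twin-width two falls apart, in a
canonical way, once none of its fibres can be split. Throughout, $G$ is a
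graph with a $2$-sequence $\cP_0,\cP_1,\dots$, and we fix a coherent
configuration on $V(G)$ in which $E(G)$ is a union of basis relations and
\emph{every fibre is irreducible}. The sequence need not be related to the
configuration in any way.

\begin{definition}
A pair $(X,Y)$ of fibres, possibly equal, is \emph{dense} if more than half of
the pairs of distinct vertices in $X\times Y$ are adjacent. The \emph{flip} of
$G$ is the graph $\widetilde G$ on $V(G)$ obtained by exchanging edges and
non-edges on every dense pair of fibres.
\end{definition}

Note that $E(\widetilde G)$ is again a union of basis relations. Our first
lemma shows that it is sparse. The argument is the one used in~\cite{TW3} to
find large complete or anticomplete pairs.

\begin{lemma}\label{L:sparse}
In $\widetilde G$, each vertex has at most $\delta|Y|$ neighbours in each
fibre $Y$, and a fibre of size one is an isolated vertex.
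\end{lemma}
\begin{proof}
If $|X|=1$, then $X\times Y$ is a single basis relation for every fibre $Y$,
which gives the second assertion. So let $X,Y$ be fibres of size greater than
$c$. Take the first partition $\cP_i$ in which some part $P$ contains at least
a tenth of $X$ or of $Y$, say of $X$. Then $i>0$, and every part contains less
than a fifth of $Y$. Hence $P$ and the parts red-adjacent to it contain less
than three fifths of $Y$. It follows that there is a set
$T\subseteq Y\setminus P$ with $|T|\ge|Y|/5$ that is complete or anticomplete
to $P$ in $G$.

So either the adjacent pairs, or the non-adjacent pairs of distinct vertices,
avoid $(P\cap X)\times T$. By Proposition~\ref{P:mixing}, this relation has
density at most $50\varepsilon\le\delta$ in $X\times Y$. The edges of
$\widetilde G$ in $X\times Y$ are the smaller of the two relations, and they
are biregular.
\end{proof}

Say that two vertices \emph{touch} if they are equal or adjacent in
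$\widetilde G$, and that two paths touch if some of their vertices do. If
$\widetilde G$ is connected, then large subsets of a fibre are joined by paths
that do not touch. We obtain these by sampling, much as induced minors are
obtained from flows in~\cite{KL}.

\begin{lemma}\label{L:paths}
Suppose $\widetilde G$ is connected and has at least two vertices. Let $Z$ be
a fibre, and let $Z_1,Z_2\subseteq Z$ satisfy $|Z_1|\ge|Z|/20$ and
$|Z_2|\ge|Z|/2$. Then $\widetilde G$ contains three paths from $Z_1$ to $Z_2$,
no two of which touch.
\end{lemma}
\begin{proof}
By Lemma~\ref{L:sparse} and Proposition~\ref{P:mixing}, every fibre has more
than $c$ elements. Let $M\in\cA$ be the adjacency matrix of $\widetilde G$.
Let $D_r$ be the set of pairs in $Z\times Z$ at distance at most $r$ in
$\widetilde G$. This is a union of basis relations. Choose $r$ least such that
the density $\sigma$ of $D_r$ exceeds $\delta$, and note that $r\ge1$.

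Pick $(z,z')\in D_r$ uniformly at random, and then a shortest path $W$ from
$z$ to $z'$ uniformly at random. Each end of $W$ is uniformly distributed in
$Z$. By Proposition~\ref{P:mixing}, the probability that $z\in Z_1$ and
$z'\in Z_2$ is at least $1/40-\varepsilon/\sigma\ge1/80$.

Call a vertex of $W$ \emph{central} if its distance from each end is at least
$(r-3)/2$. There are at most four central vertices. Let $\mu(p)$ be the
probability that $p$ is a central vertex of $W$. We claim that $\mu$ is
constant on each fibre. For $\ell\le r$, let $F_\ell(z,z')$ be
$1/(|D_r|\,M^\ell(z,z'))$ if $z,z'\in Z$ are at distance $\ell$, and $0$
otherwise. This matrix is constant on basis relations, so it lies in $\cA$.
The probability that $W$ has length $\ell$ and has $p$ in position $i$ is
\[
\sum_{z,z'}F_\ell(z,z')\,M^i(z,p)\,M^{\ell-i}(p,z')
=\bigl(M^{\ell-i}F_\ell^{\mathsf T}M^i\bigr)(p,p).
\]
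This is a diagonal entry of a matrix in $\cA$, and the claim follows.

Now take two independent copies of $W$ and suppose that they touch at vertices
$p$ and $q$. If one of these is not central, then it is within distance
$(r-4)/2$ of an end of its path, while the other is within distance $r/2$ of
an end of its path. These two ends form a pair in $D_{r-1}$. The probability
that there is such a pair of ends is at most $4\delta$. On the other hand, a
fixed vertex $q$ touches at most $\delta|Y|+1\le2\delta|Y|$ vertices of each
fibre $Y$. By the claim, it touches a central vertex of $W$ with probability
at most $2\delta\sum_p\mu(p)\le8\delta$. So the two copies touch at central
vertices with probability at most $32\delta$.

Three independent copies all lead from $Z_1$ to $Z_2$ with probability at
least $80^{-3}$. Two of them touch with probability at most
$3\cdot36\delta<80^{-3}$. So the required paths exist.
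\end{proof}

The next lemma says that, with red degree two, a pair of paths cannot be
merged along any appreciable length. Given three disjoint paths, call two
distinct parts \emph{linked} if an edge of one of the paths joins them. Call a
part \emph{thick} if it meets at least two of the paths. A \emph{corridor} is
a sequence of four distinct parts $P_1,P_2,P_3,P_4$ such that two of the paths
each have a subpath from $P_1$ to $P_4$, every edge of which lies inside some
$P_i$ or joins some $P_i$ to $P_{i+1}$. The parts of a corridor are thick.

\begin{lemma}\label{L:corridor}
Suppose that, in each of $\cP_0,\dots,\cP_t$, every thick part is linked to at
most two parts. Then $\cP_t$ has no corridor.
\end{lemma}
\begin{proof}
The partition $\cP_0$ has no thick parts. Suppose $\cP_i$, with $0<i\le t$, is
the first partition with a corridor $P_1,P_2,P_3,P_4$. One of these parts is
the union of two parts $P',P''$ of $\cP_{i-1}$. By symmetry it is $P_1$ or
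$P_2$. We find a corridor in $\cP_{i-1}$.

Suppose $P_1=P'\cup P''$. As $P_2$ is thick and linked to $P_3$, it is linked
to only one of $P'$ and $P''$, say $P'$. The last vertex in $P_1$ of each of
the two subpaths then lies in $P'$. So $P',P_2,P_3,P_4$ is a corridor.

Suppose $P_2=P'\cup P''$. As $P_3$ is thick and linked to $P_4$, it is linked
to only one of $P'$ and $P''$, say $P'$, and it is not linked to $P_1$. On
each subpath, the last vertex in $P_1\cup P''$ is therefore followed by a
vertex in $P'$. Thus $P'$ is thick. Since it is linked to $P_3$, the two last
vertices lie in the same part $P_0\in\{P_1,P''\}$. So $P_0,P',P_3,P_4$ is a
corridor.
\end{proof}

We can now put these lemmas together.

\begin{theorem}\label{T:disconnected}
If $G$ has at least two vertices, then $\widetilde G$ is disconnected.
\end{theorem}
\begin{proof}
Suppose that $\widetilde G$ is connected, so that every fibre has more than
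$c$ elements. Let $\cP_t$ be the first partition in which some part $A$
contains at least a twentieth of some fibre $Z$. In $\cP_0,\dots,\cP_t$, every
part contains less than a tenth of every fibre.

We claim that if $x\in X$ and $x'\in X'$ lie in a common part $P$ of one of
these partitions, where $X,X'$ are fibres, then for every fibre $Y$ the pairs
$(X,Y)$ and $(X',Y)$ are both dense or both not dense. Otherwise, every
$y\in Y$ that touches neither $x$ nor $x'$ is adjacent in $G$ to exactly one
of them. Such a vertex lies in $P$ or in a part red-adjacent to $P$. By
Lemma~\ref{L:sparse} there are at least $(1-4\delta)|Y|$ such vertices, while
three parts contain less than $3|Y|/10$ vertices of $Y$. This proves the
claim.

Let $Z_1=A\cap Z$. At most five parts of $\cP_t$ can be reached from $A$ by at
most two red adjacencies. Let $Z_2$ be the set of vertices of $Z$ outside
these parts, so that $|Z_2|\ge|Z|/2$. Take the three paths given by
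Lemma~\ref{L:paths}.

In each of $\cP_0,\dots,\cP_t$, a thick part $P$ is red-adjacent to every part
$P'$ linked to it. Indeed, let $xy$ be an edge of one of the paths, with
$x\in P$ and $y\in P'$, and let $x'\in P$ lie on another path. In
$\widetilde G$, the vertex $y$ is adjacent to $x$ and not to $x'$. By the
claim, the flip changes both of the pairs $xy$ and $x'y$ or neither. So in $G$
too, $y$ is adjacent to exactly one of $x$ and $x'$. Hence the hypothesis of
Lemma~\ref{L:corridor} holds.

Now consider the three paths from their last vertices in $A$ onwards. The part
$A$ is thick, so two of them continue into the same part $P_2$ of $\cP_t$.
Then $P_2$ is thick and red-adjacent to $A$. The two paths do not end in $P_2$
and do not return to $A$, so both enter the only other part $P_3$ linked to
$P_2$. Then $P_3$ is thick and red-adjacent to $P_2$, so the paths do not end
in $P_3$ either. When they first leave $P_2\cup P_3$, both enter the only part
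$P_4\ne P_2$ linked to $P_3$. Thus $A,P_2,P_3,P_4$ is a corridor, contrary to
Lemma~\ref{L:corridor}.
\end{proof}

\begin{remark}
The proof uses only the initial segment of the sequence in which all fibres
are spread over many parts. It is this that makes the flip harmless. In
Section~\ref{S:three}, by contrast, almost all of a lock is gathered into one
part before a strand is moved.
\end{remark}

\section{Isomorphism on graphs of twin-width two}\label{S:algorithm}

The algorithm alternates between splitting reducible fibres and passing to the
components of the flip. The pieces of a split fibre have no canonical order.
We therefore give them arbitrary names, and maintain a group that contains
every renaming an isomorphism might induce. From now on, $d$ is the constant
of Proposition~\ref{P:quotient}.

\begin{definition}
An \emph{instance} consists of a group $\Gamma\le\Sym(I)$ in $\cG_d$, with
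$I\ne\emptyset$, and two non-empty graphs $G,H$ of twin-width at most two,
whose vertices are coloured by terms over $I$. Write $\chi$ and $\chi'$ for
the two colourings. A \emph{solution} is an element $\gamma\in\Gamma$ such
that $(G,\chi^\gamma)\cong(H,\chi')$. An isomorphism between these coloured
graphs is a \emph{witness} for $\gamma$.
\end{definition}

The solutions form a transporter for the action of $\Gamma$ on isomorphism
types of coloured graphs. We may always assume that $G$ and $H$ have the same
number $n$ of vertices. The first of our two operations removes all reducible
fibres.

\begin{proposition}\label{P:refine}
Given an instance, we can in polynomial time either find that it has no
solution, or compute an instance on the same graphs with the following
properties.
\begin{enumerate}
\item In each graph, the colour classes are the fibres of a coherent
configuration in which the edge set is a union of basis relations and every
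fibre is irreducible.
\item The solutions of the given instance can be computed in polynomial time
from those of the new one.
\item The set $I$ and the total size of the colours have grown by an additive
term $n^{O(1)}$.
\end{enumerate}
\end{proposition}
\begin{proof}
Run the Weisfeiler--Leman algorithm on both graphs. The resulting colourings
$\psi,\psi'$ of pairs take terms as values, and use $n^{O(1)}$ new subterms.
Every witness $\varphi$ for a solution $\gamma$ satisfies
$\psi(u,v)^\gamma=\psi'(\varphi(u),\varphi(v))$. Also, $\psi(v,v)$ contains
$\chi(v)$ in a fixed position. So we may recolour each vertex $v$ by
$\psi(v,v)$, or by $\psi'(v,v)$ in $H$, without changing the solutions. If all
fibres of both graphs are irreducible, we stop.

Otherwise, compute the sets $\mathcal{E},\mathcal{E}'$ of relations given by
Proposition~\ref{P:quotient} for all fibres of $G$ and $H$ respectively. A
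base of a quotient $Q$ gives each class a name, namely its tuple of colours
towards the base. It thereby describes $Q$ by a term: the set of triples
consisting of the names of two classes and the colour of that pair. Let
$\code(Q)$ be the set of these terms, taken over all bases. It can be computed
in time $n^{O(c^2)}$. Writing $Q^\gamma$ for the result of applying $\gamma$
to the colours of $Q$, we have $Q^\gamma\cong Q'$ exactly when
$\code(Q)^\gamma=\code(Q')$. A relation $E$ is a union of basis relations, so
it is determined by the colours of the pairs $(B,B)$ in $Q_E$. Hence distinct
members of $\mathcal{E}$ have distinct codes, and likewise for $\mathcal{E}'$.

By Corollary~\ref{C:terms}, compute the transporter $\Lambda$ from
$\{\code(Q_E)\mid E\in\mathcal{E}\}$ to
$\{\code(Q_E)\mid E\in\mathcal{E}'\}$. A witness maps $\mathcal{E}$ to
$\mathcal{E}'$, so $\Lambda$ contains every solution. If it is empty, we stop.
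Otherwise, apply one element $\gamma_0\in\Lambda$ to all colours of $G$. This
multiplies the solutions and $\Lambda$ on the left by $\gamma_0^{-1}$, and so
turns $\Lambda$ into a group. The quotients of $G$ are now isomorphic to those
of $H$. We identify them by arbitrary isomorphisms, which can be found by
trying all images of a base. Let $K$ be the disjoint union of their point
sets, so that $|K|\le n^2$.

Let $\Gamma^+$ be the group of permutations of $I\sqcup K$ that restrict to
some $\gamma\in\Lambda$ on $I$, and that map each $Q_E^\gamma$ isomorphically
onto one of the quotients. Restriction to $I$ maps $\Gamma^+$ onto $\Lambda$,
with kernel $\prod_{E\in\mathcal{E}}\Aut(Q_E)$. Hence $\Gamma^+\in\cG_d$. By
trying all images of bases, we find generators for the kernel and lift the
generators of $\Lambda$.

Extend the colour of each vertex by the set of those elements of $K$ whose
classes contain it, and replace $\Gamma$ by $\Gamma^+$. Each solution of the
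new instance restricts to a solution of the previous one. Conversely, a
witness for a previous solution $\gamma$ maps classes to classes, and so
extends $\gamma$ to a solution in $\Gamma^+$.

We now repeat the whole procedure. Each repetition splits a colour class of
$G$, so there are at most $n$ of them.
\end{proof}

The second operation is elimination. Consider an instance with property~(1),
and let $D_G$ be the set of pairs of colours whose fibres form a dense pair in
$G$. This is a term over $I$. Let $S_G$ be the multiset of isomorphism types
of the coloured graphs $G[C]$, where $C$ ranges over the vertex sets of the
components of $\widetilde G$. Define $D_H$ and $S_H$ in the same way.

\begin{proposition}\label{P:components}
An element $\gamma\in\Gamma$ is a solution if, and only if, $D_G^\gamma=D_H$
and $S_G^\gamma=S_H$.
\end{proposition}
\begin{proof}
A witness maps fibres to fibres, and hence dense pairs to dense pairs. It is
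therefore an isomorphism from $\widetilde G$ to $\widetilde H$, and maps
components to components. This gives both equalities.

Conversely, the second equality provides a bijection from $V(G)$ to $V(H)$
that changes colours according to $\gamma$, and maps each $G[C]$
isomorphically onto some $H[C']$. Vertices in different components of
$\widetilde G$ are adjacent in $G$ exactly when their colours form a pair in
$D_G$, and similarly for $H$. By the first equality, the bijection is a
witness.
\end{proof}

Our main algorithmic result follows.

\begin{theorem}\label{T:two}
Isomorphism of graphs of twin-width at most two is decidable in polynomial
time.
\end{theorem}
\begin{proof}
We compute the solutions of an instance recursively. If the two graphs have
different orders, there are none. If each has one vertex, we apply
Corollary~\ref{C:terms} to their colours. Otherwise we apply
Proposition~\ref{P:refine}. By Theorem~\ref{T:disconnected}, the flips
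$\widetilde G$ and $\widetilde H$ are then both disconnected. For each
component $C$ of $\widetilde G$ and each component $C'$ of $\widetilde H$, the
graphs $G[C]$ and $H[C']$ have twin-width at most two. We solve the instance
they form, with the current group and colours. This yields the transporters
between the members of $S_G$ and those of $S_H$. Lemma~\ref{L:multisets} gives
$\Tr(S_G,S_H)$, and Corollary~\ref{C:terms} gives $\Tr(D_G,D_H)$. By
Proposition~\ref{P:components}, their intersection is the set of solutions.

Graphs of orders $n$ and $n'$ give rise to at most $2nn'-1$ calls. Indeed, if
their components have orders $n_i$ and $n'_j$, there are at least four pairs
of components, and so
\[
1+\sum_{i,j}(2n_in'_j-1)\le2nn'-1.
\]
The recursion has depth at most $n$. By property~(3) of
Proposition~\ref{P:refine}, the set $I$ and the colours remain of polynomial
size along every branch. Hence each call takes polynomial time.

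To test two uncoloured graphs for isomorphism, start with $|I|=1$, the trivial
group and a constant colouring.
\end{proof}

\begin{remark}
The bound on the twin-width is used only to ensure that the flips are
disconnected. On arbitrary input, the algorithm either answers correctly or
meets a connected flip with at least two vertices. In the latter case it has
shown that one of the graphs has twin-width at least three.
\end{remark}

Combining Theorems~\ref{T:three} and~\ref{T:two}, we obtain the
classification.

\begin{corollary}
Isomorphism of graphs of twin-width at most $k$ is decidable in polynomial
time for $k\le2$, and is $\GI$-complete for $k\ge3$.
\end{corollary}

\section{Conclusion}

The boundary between tractability and $\GI$-completeness lies between
twin-width two and twin-width three. On the tractable side, the contraction
sequence serves only to prove that a canonical decomposition makes progress.

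The exponent of our algorithm is enormous, and the algorithm decides
isomorphism without producing a canonical form. It would be interesting to
know whether the Weisfeiler--Leman algorithm of some fixed dimension
identifies all graphs of twin-width two, as it does for twin-width
one~\cite{HLPR}. This would give a canonisation algorithm that needs no group
theory.

More generally, Sections~\ref{S:groups}, \ref{S:reducible}
and~\ref{S:algorithm} apply to any hereditary class for which the conclusion
of Theorem~\ref{T:disconnected} holds. Which classes have this property?

\end{document}
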